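\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{assumption}[thm]{Assumption}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\hmu}{\widehat{\mu}}

\begin{document}

\title{Conley conjecture for Reeb flows on links of singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every Reeb flow on the link of a non-rational weighted homogeneous isolated complete intersection singularity has infinitely many simple closed orbits. More generally, this holds on the boundary of a Liouville domain with $c_1=0$, in dimension at least three, whenever the contact structure carries a periodic Reeb flow of non-positive index. This gives the contact Conley conjecture for such fillable prequantization bundles over Calabi-Yau and negative monotone bases. No non-degeneracy is assumed. The proof is based on the class of the principal orbit in symplectic cohomology, and on degree and action estimates for its powers. We also show that a symplectically degenerate maximum forces infinitely many closed Reeb orbits even when it is multiply covered.
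\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
The search for periodic orbits has driven much of the development of symplectic topology. The Conley conjecture asserts that on a large class of closed symplectic manifolds, every Hamiltonian diffeomorphism has infinitely many periodic points. After the work of Salamon-Zehnder \cite{SZ}, it was proved for tori by Hingston \cite{Hi} and for symplectically aspherical manifolds by Ginzburg \cite{Gi}. It is now known for Calabi-Yau manifolds (see Hein \cite{He}) and for negative monotone manifolds (Ginzburg-G\"urel \cite{GG2}).

There is a parallel expectation in contact geometry, called the \emph{contact Conley conjecture} (see \cite{GGM} and the survey \cite{GG3}). If $Y\to B$ is a prequantization bundle over such a manifold, then every contact form on $Y$ should have infinitely many simple closed Reeb orbits.

Much less is known about this version. Ginzburg-G\"urel-Macarini \cite{GGM} and Ginzburg-Shon \cite{GS} treat aspherical bases under further hypotheses. They separate orbits by the free homotopy classes of multiples of the fiber, which is not possible when $Y$ is simply connected. The criteria of McLean \cite{Mc} and Hryniewicz-Macarini \cite{HM} ask for superlinear growth of Floer homology, or for unbounded ranks in large degrees. Neither occurs in the presence of a periodic Reeb flow. In dimension three there is the ``two or infinity'' theorem \cite{CGHHL}. To our knowledge, the conjecture has remained open for the circle bundle over a quartic surface, a quintic threefold or a hypersurface of higher degree, even for non-degenerate contact forms.

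The purpose of this paper is to prove it for these manifolds, and for all others of their kind that have a suitable Liouville filling. The base may be an orbifold.

\begin{thm}[Theorem \ref{thm:main}]\label{thm:intro}
Let $M$ be a Liouville domain of dimension $2n\geq4$ with $c_1(M)=0$ and connected boundary $(Y,\xi)$. Suppose that $\xi$ has a contact form with periodic Reeb flow, whose principal orbits have Robbin-Salamon index $\mu\leq0$. Then \textbf{every} contact form for $\xi$ has infinitely many simple closed Reeb orbits.
\end{thm}

The main examples come from singularity theory.

\begin{cor}\label{cor:link}
Let $X\subset\C^N$ be an isolated complete intersection singularity of dimension $n\geq2$, defined by weighted homogeneous polynomials of degrees $h_1,\ldots,h_{N-n}$ for positive weights $w_1,\ldots,w_N$. Suppose that
\begin{equation}\label{eq:nonrat}
\sum_i w_i-\sum_j h_j\leq0 .
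\end{equation}
Then every contact form on the link of $X$ has infinitely many simple closed Reeb orbits.
\end{cor}

Condition \eqref{eq:nonrat} says exactly that $X$ is not a rational singularity \cite{Wa}. It includes all Brieskorn manifolds $\Sigma(a_0,\ldots,a_n)$ with $\sum 1/a_i\leq1$, many of which are homotopy spheres.

\begin{cor}\label{cor:preq}
The contact Conley conjecture holds for the following prequantization bundles $Y\to(B,\omega)$ with $B$ connected of positive dimension.
\begin{enumerate}
\item $c_1(B)=\tau[\omega]$ in $H^2(B;\R)$ with $\tau\leq0$, and $Y$ has a Liouville filling with $c_1=0$.
\item $B$ is a smooth projective complete intersection of Calabi-Yau or general type, and $\omega$ is any positive integer multiple of the Fubini-Study form.
\end{enumerate}
\end{cor}

The filling is needed for our Floer theory. We do not prove the conjecture for prequantization bundles that are not finitely covered by the boundary of such a Liouville domain.

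Let us explain the approach, which comes from the construction of Fukaya categories of Landau-Ginzburg orbifolds by Cho-Choa-Jeong \cite{CCJ}. They encode the monodromy of a weighted homogeneous polynomial in a single Floer cochain, the fundamental class of the principal Reeb orbits, whose degree is read off from the weights. They control operations with many copies of this cochain as inputs by playing the degree of the output against its action. In the log Fano and log Calabi-Yau range, this rules out the sphere bubbles that obstruct their $A_\infty$-relations.

We apply the same comparison to the powers of the principal orbit $\Gamma$, in the opposite range \eqref{eq:nonrat}, and we apply it twice. For the periodic Reeb flow, it shows that a power of $\Gamma$ extends to a cocycle none of whose powers is exact. For an arbitrary contact form, it shows that these powers cannot be carried by finitely many orbits, unless one of the orbits is very degenerate. The second use gives a general criterion.

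\begin{thm}[Theorem \ref{thm:crit}]
Let $M$ be a Liouville domain of dimension at least four with $c_1(M)=0$. If $SH^\bullet(M)$ has a non-nilpotent element of positive degree, or if $SH^0(M)$ is infinite dimensional, then every Reeb flow on $\partial M$ has infinitely many simple closed orbits.
\end{thm}

The very degenerate orbits are the \emph{symplectically degenerate maxima} of \cite{Hi}, \cite{Gi}. Ginzburg-Hein-Hryniewicz-Macarini \cite{GHHM} showed, using linearized contact homology, that a \emph{simple} Reeb orbit of this type forces infinitely many closed orbits. The orbits that we find are highly iterated, so this is not enough. We remove the simplicity assumption in Theorem \ref{thm:sdm}. For this we work near the whole circle of fixed points in the symplectization, rather than with the Poincar\'e return map.

Several other ingredients have predecessors. The use of subadditivity against a negative index is modeled on \cite{GG2}; see also the resonance theorem of Hingston-Rademacher \cite{HR}. The comparison of Hamiltonians in Section \ref{sec:sdm} follows the scheme of \cite{Gi} and \cite{GHHM}. Products of principal orbits were studied under an index positivity assumption by Uebele \cite{Ue}. Our way of turning $\Gamma$ into a cocycle is Steenrod's cochain formula for squares, whose Floer counterpart is developed in \cite{Se2}, \cite{ShZ}.

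\subsection{Example: $\boldsymbol{z_0^h+\cdots+z_n^h}$}
The link is the circle bundle over the Fermat hypersurface in $\C P^n$, and $\mu=2(n+1-h)$. For $h=1$ and $h=2$ we get the standard sphere and the unit cotangent bundle of $S^n$. Irrational ellipsoids and Katok metrics give Reeb flows on them with finitely many closed orbits. So some hypothesis on $\mu$ is necessary.

Let us see how the sign enters. Suppose that $\Gamma$ is a non-nilpotent class of degree $-\mu\neq0$, and that some contact form has finitely many simple orbits. The class $\Gamma^k$ first appears at some period $c_k$, where it is carried by an orbit of mean index $k\mu+\delta_k$ with $0\leq\delta_k\leq2n$. For large $k$, the ratio of period to mean index of these orbits is a constant $\bar c/\mu$, where $\bar c=\lim c_k/k$. Thus
\[
c_k=k\bar c+\frac{\bar c}{\mu}\,\delta_k .
\]
The sequence $c_k$ is subadditive, so $c_k\geq k\bar c$. For $h\leq n$ this gives no information. For $h>n+1$ it forces $\delta_k=0$, which never happens for a non-degenerate orbit.

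\subsection{Structure of the paper}
In Section \ref{sec:crit}, we reduce the criterion to the case of a symplectically degenerate maximum, and Section \ref{sec:sdm} deals with that case. In Section \ref{sec:gamma}, we construct the required classes from the principal orbit. Section \ref{sec:link} computes the index for links and prequantization bundles. Our conventions, and the standard facts (F1)--(F7) about Floer cohomology that we use, are collected in Appendix \ref{sec:app}.

\section{Closed Reeb orbits from a non-nilpotent class}\label{sec:crit}
Throughout the paper, $M$ is a Liouville domain of dimension $2n\geq4$ with a fixed trivialization of its canonical bundle, and $(Y,\xi)$ is its boundary. Coefficients are in $\Z/2$, and the unit of $SH^\bullet(M)$ has degree $0$.

\begin{thm}\label{thm:crit}
Suppose that one of the following holds.
\begin{enumerate}
\item There is a non-nilpotent element $\Theta\in SH^d(M)$ with $d>0$.
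\item $SH^0(M)$ is infinite dimensional.
\end{enumerate}
Then every contact form for $\xi$ has infinitely many simple closed Reeb orbits.
\end{thm}

Recall from (F5) that the local Floer cohomology of an isolated closed Reeb orbit $\gamma$ lies in degrees
\begin{equation}\label{eq:range}
-\hmu(\gamma)\leq\deg\leq-\hmu(\gamma)+2n,
\end{equation}
where $\hmu$ is the mean index.

\begin{defn}
An isolated closed Reeb orbit $\gamma$, simple or not, is a \textbf{symplectically degenerate maximum} if $HF_\loc^{-\hmu(\gamma)}(\gamma)\neq0$.
\end{defn}

Theorem \ref{thm:crit} follows from the next proposition together with Theorem \ref{thm:sdm}.

\begin{prop}\label{prop:carrier}
Assume (1) or (2). If a contact form $\alpha$ has only finitely many simple closed orbits, then it has a symplectically degenerate maximum.
\end{prop}
\begin{proof}
Let $\gamma_1,\ldots,\gamma_p$ be the simple orbits, with periods $T_i$ and mean indices $\hmu_i$. For a nonzero $x\in SH^\bullet(M)$, let $c(x)$ be the least $T\geq0$ such that $x$ comes from $SH^\bullet_{\leq T}$. If $c(x)>0$, then by (F1) there is an orbit $\gamma_i^m$ with
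\[
c(x)=mT_i,\qquad HF_\loc^{\deg x}(\gamma_i^m)\neq0 .
\]
We call it a carrier of $x$.

Assume (2). Each $SH^0_{\leq T}$ is finite dimensional, so $c$ is unbounded on $SH^0(M)$. Hence for some $i$, the orbits $\gamma_i^m$ are carriers of degree $0$ classes for infinitely many $m$. By \eqref{eq:range} we have $0\leq m\hmu_i\leq2n$ for these $m$, so $\hmu_i=0$. These carriers are symplectically degenerate maxima.

Assume (1), and put $c_k=c(\Theta^k)$. By (F2) we have $c_{k+l}\leq c_k+c_l$. Fekete's lemma gives
\begin{equation}\label{eq:fekete}
\bar c:=\lim_{k\to\infty}\frac{c_k}{k}=\inf_k\frac{c_k}{k}.
\end{equation}
Let $kd>2n$. Then $\Theta^k$ does not come from $SH^\bullet_{\leq0}=H^\bullet(M)$, so it has a carrier $\gamma_i^m$ with $i=i(k)$. By \eqref{eq:range},
\[
-m\hmu_i=kd-\delta_k\qquad\text{for some }\delta_k\in[0,2n].
\]
In particular $\hmu_i<0$. With $\rho_i=T_i/|\hmu_i|>0$, we obtain $c_k=\rho_{i(k)}(kd-\delta_k)$.

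There are only finitely many numbers $\rho_i$, and $c_k/k\to\bar c$. Therefore $\rho_{i(k)}d=\bar c$ for large $k$, and
\[
c_k=k\bar c-\rho_{i(k)}\delta_k .
\]
Since $c_k\geq k\bar c$ by \eqref{eq:fekete}, we get $\delta_k=0$. So the carrier is a symplectically degenerate maximum.
\end{proof}

\section{Symplectically degenerate maxima}\label{sec:sdm}
We prove the following theorem in this section.

\begin{thm}\label{thm:sdm}
If a contact form for $\xi$ has a symplectically degenerate maximum, simple or not, then it has infinitely many simple closed Reeb orbits.
\end{thm}

Suppose that $\alpha$ has finitely many simple orbits, and that $\gamma$ is a symplectically degenerate maximum of period $T$. Take a radial Hamiltonian $H=h(r)$ as in Appendix \ref{sec:app}, with $h'(r_0)=T$, and let $\psi$ be its time-one map. The embedded circle
\[
Z=\{r_0\}\times\mathrm{im}(\gamma)
\]
is an isolated set of fixed points of $\psi$. By (F5), $d\psi$ is unipotent at each point of $Z$.

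Let $\T=\R^{2n}/\Z^{2n}$ be the standard symplectic torus. By the isotropic neighborhood theorem, we can identify a neighborhood of $Z$ in $\widehat M$ with a neighborhood of a coordinate circle in $\T$. We denote that circle by $Z$ as well, and use the flat coordinates of $\T$ near it. The proof has three steps.

\subsection{Step I: a generating function near the circle}

\begin{lemma}\label{lem:gf}
On a neighborhood of $Z$ there are a function $F$ and a Hamiltonian $K_s$, $s\in[0,1]$, with the following properties.
\begin{enumerate}
\item $F\geq0$, and both the zero set and the critical set of $F$ are equal to $Z$.
\item The flow $\psi_s$ of $K_s$ satisfies $\psi_1=\psi$, and $C^{-1}F\leq K_s\leq CF$ for a constant $C\geq1$.
\item $Z$ is uniformly isolated for the family $\tau F$, when $\tau$ ranges over any compact subset of $(0,\infty)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Since $I+d\psi$ is invertible along $Z$, the midpoint $z=(x+\psi(x))/2$ is a coordinate near $Z$. The vector field $X(z)=\psi(x)-x$ is symplectic, and it vanishes exactly on $Z$. So $X=X_F$ for a function $F$ with $F|_Z=0$. Put $B=dX$. Along $Z$ we have $B=2(d\psi-I)(d\psi+I)^{-1}$, which is nilpotent.

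Therefore, for all $s\in[0,1]$, the formula
\[
\psi_s:\ z-\tfrac s2X(z)\longmapsto z+\tfrac s2X(z)
\]
defines a symplectic map near $Z$. Its fixed point set is $Z$ when $s>0$, and its derivative along $Z$ is unipotent. Let $\kappa_s$ be the inverse of $z\mapsto z+\frac s2X(z)$. Differentiating in $s$, we find that $\psi_s$ is generated by the vector field
\begin{equation}\label{eq:field}
y\longmapsto\left(I-\tfrac s2B(z)\right)^{-1}X(z),\qquad z=\kappa_s(y).
\end{equation}
Since $B$ is infinitesimally symplectic, this is the Hamiltonian vector field of $K_s:=F\circ\kappa_s$.

\emph{Proof of (1).} The paths $\varphi_H^s$ and $\psi_s$ differ by a loop, and the second path has mean index $0$ along $Z$. By (F6),
\[
HF^0_\loc(K,Z)\cong HF_\loc^{-\hmu(\gamma)}(\gamma)\neq0 .
\]
We deform $K$ to a small multiple of $F$ in two stages. First we use the Hamiltonians $sK_{st}$, whose time-one maps are $\psi_s$, to decrease $s$ from $1$ to a small positive value. Then we use $sF\circ\kappa_{\theta st}$ for $\theta\in[0,1]$. By \eqref{eq:field}, the latter has the vector field $s\big(X(y)+O(s|X(y)|)\big)$. Along its trajectory from $y_0$ we have $X(y(t))=X(y_0)+O(s|X(y_0)|)$. So its time-one map moves $y_0$ by $s\big(X(y_0)+O(s|X(y_0)|)\big)$, which is nonzero unless $y_0\in Z$. Thus $Z$ is uniformly isolated in both stages.

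By (F3) and (F4), we get $H^0(P,P^-)\neq0$, where $P$ is a connected isolating block of $Z$ for the downward gradient flow of $F$, and $P^-$ is its exit set. Hence $P^-$ is empty. Every downward trajectory in $P$ then tends to $Z$, so $F>0$ on $P\setminus Z$.

\emph{Proof of (2).} A non-negative smooth function satisfies $|dF|^2\leq C_1F$ on a smaller neighborhood. For $z=\kappa_s(y)$ we have $|\partial_sz|\leq C_2|dF(z)|$. Therefore $|\partial_sK_s(y)|\leq C_1C_2K_s(y)$. Since $K_0=F$, Gronwall's inequality gives (2).

\emph{Proof of (3).} The flow $\varphi^t$ of $F$ satisfies $X(\varphi^t(x))=d\varphi^t(x)X(x)$. Hence
\[
\varphi^\tau(x)-x=\Big(\int_0^\tau d\varphi^t(x)\,dt\Big)X(x).
\]
For $x\in Z$ the integral is $\int_0^\tau e^{tB}dt$, whose only eigenvalue is $\tau$. So it is invertible on a neighborhood of $Z$ that is uniform for $\tau$ in a compact set. The fixed points in this neighborhood are zeros of $X$.
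\end{proof}

\subsection{Step II: a class that dies at small action}

\begin{lemma}\label{lem:gap}
For every sufficiently small $\varepsilon>0$, there are infinitely many $k$ such that $kT$ is the only period of $\alpha$ in $[kT-\varepsilon,kT+\varepsilon]$.
\end{lemma}
\begin{proof}
Let $T_i$ be the period of a simple orbit. If $T/T_i$ is rational, the numbers $kT-mT_i$ lie in a discrete subgroup of $\R$. If it is irrational, the integers $k$ with $\mathrm{dist}(kT,T_i\Z)\leq\varepsilon$ have density $2\varepsilon/T_i$ by equidistribution. The sum of these finitely many densities is less than $1$ for small $\varepsilon$.
\end{proof}

Fix closed tubular neighborhoods $N_0\subset N\subset N'$ of $Z$, each in the interior of the next, on which Lemma \ref{lem:gf} holds. By the monotonicity lemma there is $\varepsilon_0>0$ such that a curve which crosses the shell $N\setminus N_0$, and is holomorphic there for the flat complex structure, has area at least $\varepsilon_0$ in the shell. We make the following choices, in this order.
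\begin{itemize}
\item Choose $\varepsilon<\varepsilon_0/2$ as in Lemma \ref{lem:gap}.
\item Choose $\delta>0$ so that $U=\{x\in N':F(x)\leq2\delta\}$ lies in the interior of $N_0$, and is displaced in $\T$ by a Hamiltonian of Hofer norm less than $\varepsilon/8$. This is possible because $n\geq2$, so that $U$ projects to a small disc in one of the two-dimensional factors of $\T$.
\item Choose a smooth non-decreasing function $\chi$ with $\chi(x)\leq x$, with $\chi(x)=x$ near $0$, and with $\chi(x)=\delta$ for $x\geq2\delta$. Put $G=C^{-1}\chi(F)$, and extend it to $\T$ by the constant $c=\delta/C$.
\item Choose $k$ as in Lemma \ref{lem:gap} with $kc>\varepsilon$.
\item Finally, $\eta\in(0,\varepsilon/4)$ is sufficiently small, depending on all of the above.
\end{itemize}
Action spectra are nowhere dense. We move the ends of action intervals slightly to avoid them, without further comment.

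\begin{lemma}\label{lem:die}
On $\T$, there is a class $\zeta\in HF^0_{(-\eta,\eta)}(kG)$ whose component in $HF^0_\loc(kG,Z)$ is nonzero, and whose image in $HF^0_{(-\eta,\varepsilon)}(kG)$ is zero.
\end{lemma}
\begin{proof}
Let $\tau_0>0$ be so small that the Floer cohomology of $\tau_0G$ is its Morse cohomology. The unit of $H^0(\T)$ gives a class in $HF^0_{\leq\eta}(\tau_0G)$. Its component at $Z$ is nonzero, because $Z$ is the absolute minimum of $G$. Let $\widetilde\zeta\in HF^0_{\leq\eta}(kG)$ be its image under continuation along the increasing family $\tau G$, $\tau_0\leq\tau\leq k$. Let $\zeta$ be the projection of $\widetilde\zeta$ to the interval $(-\eta,\eta)$. By Lemma \ref{lem:gf} (3) and (F3), the component of $\zeta$ at $Z$ is nonzero.

By (F7), the filtered Floer cohomology of $kG$ is $\varepsilon/4$-interleaved with that of the constant $kc$. The latter does not change above the level $-kc$. Hence the image of $\widetilde\zeta$ in $HF_{\leq\eta+\varepsilon/2}(kG)$ comes from $HF_{\leq-kc+\eta+\varepsilon/4}(kG)$. We have $\eta+\varepsilon/2<\varepsilon$ and $-kc+\eta+\varepsilon/4<-\eta$. So $\zeta$ vanishes in the interval $(-\eta,\varepsilon)$.
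\end{proof}

\subsection{Step III: comparison with $\boldsymbol{kH}$}
Let $\nu:[0,1]\to[0,1]$ be smooth and non-decreasing, equal to $0$ near $0$ and to $1$ near $1$. The embeddings
\[
\ell_t=\varphi_H^t\circ\psi_{\nu(t)}^{-1}:N'\longrightarrow\widehat M
\]
extend to a smooth $1$-periodic family. We use $\ell_{kt}$ as a moving frame in the sense of (F6). In this frame $kH$ becomes
\[
K^{(k)}_t=b(t)K_{\nu(kt)},\qquad b(t)=k\nu'(kt),
\]
where $kt$ is taken modulo $1$. Here $b\geq0$ has mean $k$. So $bG$ is a time reparametrization of $kG$, and we identify their Floer cohomology groups. Lemma \ref{lem:gf} (2) gives $bG\leq K^{(k)}\leq bCF$ on $N'$.

Let $\vartheta\geq0$ be a cutoff function with compact support in the interior of $N'$, equal to $1$ on $N$. Define Hamiltonians on $\widehat M$ by
\begin{align*}
H_-&=kH+\big(\vartheta\cdot(bG-K^{(k)})\big)\circ\ell_{kt}^{-1},\\
H_+&=kH+\big(\vartheta\cdot(bCF-K^{(k)})\big)\circ\ell_{kt}^{-1}.
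\end{align*}
Then $H_-\leq kH\leq H_+$. In the moving frame, $H_-$ and $H_+$ are equal to $bG$ and $bCF$ on $N$. The orbits through $Z$ have the same action $A=k\fa(T)$ for all three Hamiltonians. Put
\[
I_0=(A-\eta,A+\eta),\qquad I_1=(A-\eta,A+\varepsilon).
\]

\begin{lemma}\label{lem:summand}
For $j=0,1$, the group $HF_{I_j-A}(kG)$ on $\T$ is a direct summand of $HF_{I_j}(H_-)$, up to a shift of degree. The splittings are compatible with the maps from $I_0$ to $I_1$.
\end{lemma}
\begin{proof}
In the moving frame, $H_-$ depends only on time in the shell $N\setminus N_0$. The orbits there have action $A-kc\notin I_1$, so we do not need to perturb them. Choose the almost complex structure to be the flat one in the shell, again in the moving frame. Floer cylinders are then holomorphic in the shell.

The interval $I_1$ has length less than $\varepsilon_0$. So no cylinder between orbits with action in $I_1$ crosses the shell. Consequently, the orbits that are contractible loops in $N_0$ in the moving frame span a direct summand of the complex, and the cylinders between them stay in $N$. The same argument applies to $bG$ on $\T$, all of whose orbits with action in $I_1-A$ lie in $U$. Since $\pi_1(N)$ injects into $\pi_1(\T)$, the two complexes are identified by (F6).
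\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sdm}]
Consider the commutative diagram
\[
\begin{array}{ccccc}
HF_{I_0}(H_-)&\longrightarrow&HF_{I_0}(kH)&\longrightarrow&HF_{I_0}(H_+)\\
\downarrow&&\downarrow&&\\
HF_{I_1}(H_-)&\longrightarrow&HF_{I_1}(kH)&&
\end{array}
\]
By Lemma \ref{lem:summand}, we may regard $\zeta$ as an element of the upper left group. By Lemma \ref{lem:die}, the left vertical map sends it to zero. By Lemma \ref{lem:gap} and \eqref{eq:action}, $A$ is the only action value of $kH$ in $I_1$. So the middle vertical map is an isomorphism. It follows that $\zeta$ maps to zero in $HF_{I_0}(kH)$.

On the other hand, the composite of the top row is induced by the linear homotopy from $H_-$ to $H_+$. Near $Z$, in the moving frame, this homotopy is the family $\tau bF$ with $C^{-1}\leq\tau\leq C$. It is increasing, and it is uniformly isolated by Lemma \ref{lem:gf} (3). By (F3), the composite is an isomorphism on the local summands at $Z$. So it does not kill $\zeta$, a contradiction.
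\end{proof}

\section{The principal orbit $\Gamma$ and its powers}\label{sec:gamma}
In this section we work in the following setting.

\begin{assumption}\label{as:main}
The Liouville domain $M$ satisfies the following.
\begin{enumerate}
\item $Y=\partial M$ is connected.
\item There is a contact form $\alpha_0$ for $\xi$ whose Reeb flow is an effective action of $\R/\Z$.
\item The orbits of period $1$ have Robbin-Salamon index $\mu\leq0$.
\end{enumerate}
\end{assumption}

\begin{thm}\label{thm:main}
Let $M$ satisfy Assumption \ref{as:main}. If $\mu<0$, then $SH^\bullet(M)$ has a non-nilpotent element of positive degree. If $\mu=0$, then $SH^0(M)$ is infinite dimensional. In both cases, every contact form for $\xi$ has infinitely many simple closed Reeb orbits.
\end{thm}

The last statement follows from the first two by Theorem \ref{thm:crit}. We write $d=-\mu\geq0$.

\subsection{Degrees of the Morse-Bott components}
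The periods of $\alpha_0$ lie in $\frac1q\Z$ for some integer $q\geq1$. The orbits of period $l$ form Morse-Bott families, which are the components $\Sigma$ of the fixed locus of the time-$l$ map. By (F4), such a family contributes $H^{\bullet-\star(\Sigma)}(\Sigma)$. The next lemma is the counterpart, for a general circle action, of the inequality between degree and period in \cite{CCJ}.

\begin{lemma}\label{lem:deg}
A family $\Sigma$ of period $l$ contributes only to degrees in $[ld,ld+2n]$. The shift $\star(\Sigma)$ is an even integer. It equals $ld$ if $l\in\Z$, and it is greater than $ld$ otherwise.
\end{lemma}
\begin{proof}
The $q$-th iterate of an orbit of period $l$ runs $ql$ times around an orbit of period $1$. So its mean index is $l\mu$, and the first claim follows from (F5).

Choose an invariant compatible complex structure on $\xi$. The linearized flow along the orbit is then a path in $U(n-1)$. Relative to its ends, it is homotopic to a diagonal path with rotation numbers $s_1,\ldots,s_{n-1}$, where $2\sum s_j=l\mu$. The $j$-th factor has Robbin-Salamon index $2s_j$ if $s_j\in\Z$, and $2\lfloor s_j\rfloor+1$ otherwise. Also $\dim\Sigma=1+2\#\{j:s_j\in\Z\}$. Substituting in (F4), we obtain
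\[
\star(\Sigma)=-2\sum_j\lfloor s_j\rfloor=ld+2\sum_j\big(s_j-\lfloor s_j\rfloor\big).
\]
All the $s_j$ are integers if and only if $\Sigma=Y$. As the action is effective, this happens if and only if $l\in\Z$.
\end{proof}

\subsection{Products of principal orbits}
Fix a radial Hamiltonian $H=h(r)$ for $\alpha_0$ with $h'(r_0)=1$, and put $a=\fa(1)$ and $\delta_0=1/(2q)$. By \eqref{eq:action}, the only orbits of $kH$ with action in $(ka-\delta_0,ka]$ are those of period $k$. They form the family $\{r_0\}\times Y$. Hence
\[
HF^{kd}_{(ka-\delta_0,\,ka]}(kH)\cong H^0(Y)=\Z/2 .
\]
We denote the generator by $\Gamma_k$, and call $\Gamma=\Gamma_1$ the \textbf{principal orbit}.

\begin{lemma}\label{lem:prod}
We have $\Gamma_k\cdot\Gamma_l=\Gamma_{k+l}$.
\end{lemma}
\begin{proof}
The action of the output family is the sum of the actions of the input families. So the curves that we count have arbitrarily small energy. By (F3), they lie in a thin collar of $\{r_0\}\times Y$.

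On this collar the Hamiltonian $r$ generates a circle action $R_t$. The closed one-form $\beta$ of (F2) has integer periods, so the substitution
\[
v(z)=R_{-\int^z\beta}\,u(z)
\]
is well-defined. It turns the equation for $H$ into the equation for $G_0=h(r)-r+\mathrm{const}$, and identifies the two local products. We choose the constant so that $G_0(r_0)=0$. Then $G_0$ has a Morse-Bott minimum along $\{r_0\}\times Y$.

This set is uniformly isolated for $\tau kG_0$, $\tau lG_0$ and $\tau(k+l)G_0$ with $\tau\in(0,1]$. By (F3), we may replace $G_0$ by a very small multiple. Extend it to a $C^2$-small function $\widetilde G$ on $\widehat M$ of small positive slope at infinity, which is positive away from $\{r_0\}\times Y$.

Now $HF^\bullet(m\widetilde G)=H^\bullet(M)$ for $m=k,l,k+l$, and the product is the cup product. The projection to the local Floer cohomology of the minimum is multiplicative, because the minimum has the largest action. It sends $1$ to the generator of $H^0(Y)$. The lemma follows from $1\cdot1=1$.
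\end{proof}

The class $\Gamma$ need not extend to a cocycle, since its differential may involve shorter orbits. Squaring pushes this differential twice as far down.

\begin{lemma}\label{lem:square}
Let $u\in HF^\bullet_{(b-\delta,\,b]}(kH)$. Then $u\cdot u\in HF^\bullet_{(2b-\delta,\,2b]}(2kH)$ lifts to $HF^\bullet_{(2b-2\delta,\,2b]}(2kH)$.
\end{lemma}
\begin{proof}
Represent $u$ by a cochain $x$ of action at most $b$ such that $\partial x$ has action at most $b-\delta$. With the operation $\cup_1$ of (F2), put
\[
y=x\cdot x+x\cup_1\partial x .
\]
The first term has action at most $2b$, and the second at most $2b-\delta$. Modulo $2$ we have $\partial y=\partial x\cup_1\partial x$, which has action at most $2b-2\delta$. So $y$ represents a lift. These bounds hold up to arbitrarily small errors from the perturbations. The errors do not matter, because the action spectra are finite.
\end{proof}

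\subsection{Proof of Theorem \ref{thm:main}}
\subsubsection{The case $\mu<0$}
Apply Lemmas \ref{lem:prod} and \ref{lem:square} repeatedly, starting from $\Gamma$. For each $k=2^j$, we obtain a lift of $\Gamma_k$ to
\[
HF^{kd}_{(ka-k\delta_0,\,ka]}(kH).
\]
The obstruction to lifting it further to $HF^{kd}_{\leq ka}(kH)$ lies in $HF^{kd+1}_{\leq ka-k\delta_0}(kH)$. Since $\fa'\leq2$, the orbits in this range have period at most $k(1-\delta_0/2)$. By Lemma \ref{lem:deg}, they and the constant orbits have degree at most
\[
kd-kd\delta_0/2+2n .
\]
As $d>0$, this is less than $kd+1$ for large $k$. Fix such a $k$. We get a class $\Theta\in SH^{kd}_{\leq k}$ which projects to $\Gamma_k$.

By Lemma \ref{lem:prod}, the power $\Theta^m\in SH^{mkd}_{\leq mk}$ projects to $\Gamma_{mk}$, so it is nonzero. By Lemma \ref{lem:deg} again, orbits of period greater than $mk$ have degree greater than $mkd$. Hence $SH^{mkd}_{\leq mk}\to SH^{mkd}(M)$ is injective. Thus the image of $\Theta$ in $SH^{kd}(M)$ is not nilpotent.

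\subsubsection{The case $\mu=0$}
By Lemma \ref{lem:deg}, no orbit has negative degree, and the orbits of period $0<l<1$ have degree at least $2$. The second fact shows that $\Gamma$ lifts to $HF^0_{(0,a]}(H)$. Lemma \ref{lem:square} with $\delta=b$ then gives a lift of $\Gamma_k$ to $HF^0_{(0,ka]}(kH)$ for each $k=2^j$.

These groups are the stages $SH^{+,0}_{\leq k}$ of positive symplectic cohomology. They inject into $SH^{+,0}(M)$, because there is nothing in degree $-1$. Our lifts have nonzero leading terms at distinct periods, so they are linearly independent. Thus $SH^{+,0}(M)$ is infinite dimensional. The exact sequence
\[
SH^0(M)\longrightarrow SH^{+,0}(M)\longrightarrow H^1(M)
\]
shows that $SH^0(M)$ is infinite dimensional as well. \qed

\section{Links, prequantization bundles and their indices}\label{sec:link}

\begin{proof}[Proof of Corollary \ref{cor:link}]
Let $f_1,\ldots,f_{N-n}$ be the equations of $X$. The link $Y=X\cap S^{2N-1}$ is connected since $n\geq2$. Its contact structure is the kernel of $\lambda_0=\sum(x_idy_i-y_idx_i)$. The circle action
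\[
g_t(z)=(e^{2\pi iw_1t}z_1,\ldots,e^{2\pi iw_Nt}z_N)
\]
preserves $Y$ and $\lambda_0$, and $\lambda_0$ is positive on its generator $V$. So it is the Reeb flow of $\alpha_0=\lambda_0/\lambda_0(V)$.

The Milnor fiber $M$ is a Liouville filling of $Y$. Its canonical bundle is trivialized by the residue form
\[
\Omega=\frac{dz_1\wedge\cdots\wedge dz_N}{df_1\wedge\cdots\wedge df_{N-n}} .
\]
This form is defined on all the nearby fibers. So along the boundary we may compute with the same form on $X\setminus\{0\}$. There we have
\[
g_t^*\Omega=e^{2\pi it(\sum w_i-\sum h_j)}\,\Omega,
\]
and $TX|_Y=\xi\oplus\C V$ with $V$ invariant. Hence the linearized flow on $\xi$ for $t\in[0,1]$ is a unitary loop of index $2(\sum w_i-\sum h_j)$. Passing to the effective action divides this number by the order of the kernel. So \eqref{eq:nonrat} gives $\mu\leq0$, and Theorem \ref{thm:main} applies.
\end{proof}

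\begin{proof}[Proof of Corollary \ref{cor:preq}]
For (1), the rotation of the fibers is a periodic Reeb flow, and $\det\xi$ is the pullback of $\det TB$. The filling provides a nowhere vanishing section of $\det\xi$. The circle action multiplies it by a function of winding number $\mu/2$ along each fiber. After averaging, we may take this function to be a character. Thus $c_1(B)=\frac\mu2[\omega]$, with the sign fixed by the example $S^{2n-1}\to\C P^{n-1}$. So $\mu=2\tau\leq0$, and Theorem \ref{thm:main} applies.

For (2), the affine cone over $B$ satisfies \eqref{eq:nonrat} by the adjunction formula. The bundle $Y$ is the quotient of its link by a finite cyclic group acting freely. A contact form on $Y$ with finitely many simple orbits would lift to such a form on the link, contradicting Corollary \ref{cor:link}.
\end{proof}

\appendix
\section{Filtered and local Floer cohomology}\label{sec:app}
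We state the standard facts that were used above. We refer to \cite{Se1}, \cite{Ri} for symplectic cohomology and its product, and to \cite{Gi}, \cite{GG1}, \cite{Mc}, \cite{ShZ} for local Floer cohomology.

\subsection{Setup}
Let $\alpha$ be a contact form for $\xi$ whose set of periods is discrete. We write the end of the completion $\widehat M$ as $[1,\infty)\times Y$, with Liouville form $\lambda=r\alpha$. Hamiltonians on $\widehat M$ are linear in $r$ at infinity, with a slope that is not a period, and $X_r$ is the Reeb field. The action of a loop is $\int x^*\lambda-\int H\,dt$. The degree is $n-\mu_{CZ}$, which is the Morse index for a $C^2$-small function.

The differential $\partial$ raises degree and lowers action. We write $HF_I(H)$ for the Floer cohomology in an action interval $I$. If the spectrum is finite, $(a,b]$ stands for $(a+\eta,b+\eta)$ with $\eta>0$ small. For $H\leq H'$ there is a continuation map $HF_I(H)\to HF_I(H')$. On the torus $\T$ we use the same conventions, with contractible loops.

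A \emph{radial Hamiltonian} vanishes on the interior of the domain and equals $h(r)$ on the end. Here $h''>0$ on $(1,2)$, and $h'=\sigma$ on $[2,\infty)$ for some $\sigma$ that is not a rational multiple of a period. Define $\fa$ by $\fa(h'(r))=rh'(r)-h(r)$. A Reeb orbit of period $T<k\sigma$ gives a circle of orbits of $kH$, with action
\begin{equation}\label{eq:action}
k\,\fa(T/k),\qquad\text{where }\fa(0)=0\text{ and }1\leq\fa'\leq2 .
\end{equation}

\begin{itemize}
\item[(F1)] The groups $SH_{\leq T}=HF_{\leq k\fa(T/k)}(kH)$ are finite dimensional and independent of $k$ and $H$. We have $SH^\bullet_{\leq0}=H^\bullet(M)$. The direct limit is $SH^\bullet(M)$, which does not depend on $\alpha$. For a period $T$, the third term in the long exact sequence of $SH_{<T}\to SH_{\leq T}$ is the sum of the local Floer cohomologies of the families of period $T$. Using the intervals $(0,k\fa(T/k)]$ instead gives the positive groups $SH^+_{\leq T}$.

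\item[(F2)] A closed one-form $\beta$ on the pair of pants, with weights $k$, $l$ and $k+l$ at the ends, defines a product $CF(kH)\otimes CF(lH)\to CF((k+l)H)$. The energy of a curve is the total action of the inputs minus that of the output, up to an error that tends to zero with the perturbations. We get products $SH_{\leq S}\otimes SH_{\leq T}\to SH_{\leq S+T}$, which induce the ring structure of $SH^\bullet(M)$. For $k=l$, a path of such data that exchanges the two inputs defines an operation $\cup_1$ of degree $-1$. It obeys the same action estimate, and
\[
\partial(x\cup_1y)=\partial x\cup_1y+x\cup_1\partial y+x\cdot y+y\cdot x .
\]
\end{itemize}

\subsection{Local Floer cohomology}
Let $Z$ be a compact connected set of fixed points of the time-one map of $H$, all of the same action $A$. It is \emph{isolated} if some neighborhood contains no other fixed point. It is \emph{uniformly isolated} for a family of Hamiltonians if one neighborhood works for the whole family. The group $HF_\loc(H,Z)$ is defined by the orbits and cylinders near $Z$ of a small perturbation. For a Reeb orbit $\gamma$, we write $HF_\loc(\gamma)$ for the group of the corresponding circle of a radial Hamiltonian.

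\begin{itemize}
\item[(F3)] A solution of sufficiently small energy with one end near $Z$ stays near $Z$. Indeed, by compactness each of its loops is close to a periodic orbit, and the domain is connected. It follows that $HF_\loc(H,Z)$ is a direct summand of $HF_{(A-\eta,A+\eta)}(H)$ for small $\eta$. The local groups and their products are invariant under uniformly isolated deformations. Suppose that such a deformation is increasing, and does not change the orbits through $Z$ or their action. Then for small $\eta$ its continuation map preserves the splitting, and is an isomorphism on the local summand. (Divide it into short steps, each of which has a local inverse given by curves of small energy.)

\item[(F4)] For a $C^2$-small function, $HF^\bullet_\loc$ is the local Morse cohomology $H^\bullet(P,P^-)$, where $P$ is an isolating block for the downward gradient flow with exit set $P^-$. For a Morse-Bott family $\Sigma$ of Reeb orbits, it is $H^{\bullet-\star(\Sigma)}(\Sigma;\Z/2)$, where
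\[
\star(\Sigma)=n-\mu_{RS}(\Sigma)-\tfrac12(\dim\Sigma+1).
\]
See \cite{CFHW}, \cite{KvK}.

\item[(F5)] The mean index satisfies $\hmu(\gamma^m)=m\hmu(\gamma)$. The local Floer cohomology of an isolated orbit, or of a Morse-Bott family, of mean index $\hmu$ lies in degrees $[-\hmu,-\hmu+2n]$. An endpoint of this interval can occur only if all eigenvalues of the linearized time-one map are equal to $1$. See \cite{SZ}, \cite{GG1}.

\item[(F6)] Let $\ell_t:N'\to\widehat M$ be a $1$-periodic Hamiltonian family of embeddings. The substitution $u(s,t)=\ell_t(v(s,t))$ identifies the Floer equation of $H$ in $\bigcup_t\{t\}\times\ell_t(N')$ with the Floer equation of a Hamiltonian on $N'$, for the pulled back almost complex structure. We call the latter Hamiltonian $H$ \emph{in the moving frame}. Adding $P_t\circ\ell_t^{-1}$ to $H$ adds $P_t$ to it. On loops that are contractible in $N'$, the actions differ by a constant, and $\mu_{CZ}$ and $\hmu$ are shifted by the same integer.

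\item[(F7)] Suppose that a compact set $U\subset\T$ is displaced by a Hamiltonian $L$ of Hofer norm less than $e$. If $G$ is equal to a constant outside $U$, then $a\mapsto HF_{\leq a}(G)$ is $2e$-interleaved with the corresponding module of that constant; compare \cite{Us}. To see this, let the constant be $0$ and let $L$ be non-degenerate. The fixed points of $\varphi_L^1\circ\varphi_G^s$ and their actions do not depend on $s$, so neither does the barcode. Now apply Hofer continuity at $s=0$ and at $s=1$.
\end{itemize}

\begin{thebibliography}{CGHHL}
\bibitem[CCJ]{CCJ} C.-H. Cho, D. Choa and W. Jeong, \emph{Fukaya category for Landau-Ginzburg orbifolds}, arXiv:2010.09198.
\bibitem[CFHW]{CFHW} K. Cieliebak, A. Floer, H. Hofer and K. Wysocki, \emph{Applications of symplectic homology II: stability of the action spectrum}, Math. Z. 223 (1996).
\bibitem[CGHHL]{CGHHL} D. Cristofaro-Gardiner, U. Hryniewicz, M. Hutchings and H. Liu, \emph{Proof of Hofer-Wysocki-Zehnder's two or infinity conjecture}, arXiv:2310.07636.
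\bibitem[Gi]{Gi} V. Ginzburg, \emph{The Conley conjecture}, Ann. of Math. 172 (2010).
\bibitem[GG1]{GG1} V. Ginzburg and B. G\"urel, \emph{Local Floer homology and the action gap}, J. Symplectic Geom. 8 (2010).
\bibitem[GG2]{GG2} V. Ginzburg and B. G\"urel, \emph{Conley conjecture for negative monotone symplectic manifolds}, Int. Math. Res. Not. (2012).
\bibitem[GG3]{GG3} V. Ginzburg and B. G\"urel, \emph{The Conley conjecture and beyond}, Arnold Math. J. 1 (2015).
\bibitem[GGM]{GGM} V. Ginzburg, B. G\"urel and L. Macarini, \emph{On the Conley conjecture for Reeb flows}, Internat. J. Math. 26 (2015).
\bibitem[GHHM]{GHHM} V. Ginzburg, D. Hein, U. Hryniewicz and L. Macarini, \emph{Closed Reeb orbits on the sphere and symplectically degenerate maxima}, Acta Math. Vietnam. 38 (2013).
\bibitem[GS]{GS} V. Ginzburg and J. Shon, \emph{On the filtered symplectic homology of prequantization bundles}, Internat. J. Math. 29 (2018).
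\bibitem[He]{He} D. Hein, \emph{The Conley conjecture for irrational symplectic manifolds}, J. Symplectic Geom. 10 (2012).
\bibitem[Hi]{Hi} N. Hingston, \emph{Subharmonic solutions of Hamiltonian equations on tori}, Ann. of Math. 170 (2009).
\bibitem[HR]{HR} N. Hingston and H.-B. Rademacher, \emph{Resonance for loop homology of spheres}, J. Differential Geom. 93 (2013).
\bibitem[HM]{HM} U. Hryniewicz and L. Macarini, \emph{Local contact homology and applications}, J. Topol. Anal. 7 (2015).
\bibitem[KvK]{KvK} M. Kwon and O. van Koert, \emph{Brieskorn manifolds in contact topology}, Bull. Lond. Math. Soc. 48 (2016).
\bibitem[Mc]{Mc} M. McLean, \emph{Local Floer homology and infinitely many simple Reeb orbits}, Algebr. Geom. Topol. 12 (2012).
\bibitem[Ri]{Ri} A. Ritter, \emph{Topological quantum field theory structure on symplectic cohomology}, J. Topol. 6 (2013).
\bibitem[SZ]{SZ} D. Salamon and E. Zehnder, \emph{Morse theory for periodic solutions of Hamiltonian systems and the Maslov index}, Comm. Pure Appl. Math. 45 (1992).
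\bibitem[Se1]{Se1} P. Seidel, \emph{A biased view of symplectic cohomology}, Current Developments in Mathematics 2006.
\bibitem[Se2]{Se2} P. Seidel, \emph{The equivariant pair-of-pants product in fixed point Floer cohomology}, Geom. Funct. Anal. 25 (2015).
\bibitem[ShZ]{ShZ} E. Shelukhin and J. Zhao, \emph{The $\Z/(p)$-equivariant product-isomorphism in fixed point Floer cohomology}, J. Symplectic Geom. 19 (2021).
\bibitem[Ue]{Ue} P. Uebele, \emph{Periodic Reeb flows and products in symplectic homology}, J. Symplectic Geom. 17 (2019).
\bibitem[Us]{Us} M. Usher, \emph{Hofer's metrics and boundary depth}, Ann. Sci. \'Ec. Norm. Sup\'er. 46 (2013).
\bibitem[Wa]{Wa} K. Watanabe, \emph{Rational singularities with $k^*$-action}, in Commutative Algebra (Trento, 1981), Dekker, 1983.
\end{thebibliography}

\end{document}
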